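\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}} \def\FF{{\mathbb F}} \def\NN{{\mathbb N}}
\def\PP{{\mathbb P}} \def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}} \def\cB{{\mathcal B}} \def\cG{{\mathcal G}}
\def\cK{{\mathcal K}} \def\cM{{\mathcal M}} \def\cN{{\mathcal N}}
\def\cO{{\mathcal O}} \def\cT{{\mathcal T}} \def\cY{{\mathcal Y}}
\def\fa{{\mathfrak a}} \def\fm{{\mathfrak m}} \def\fp{{\mathfrak p}}
\def\fZ{{\mathfrak Z}} \def\fD{{\mathfrak D}}
\def\ve{\varepsilon}
\def\GK{\operatorname{GKdim}} \def\Sh{\operatorname{Sh}}
\def\Sym{\operatorname{Sym}} \def\Rel{\operatorname{Rel}}
\def\Res{\operatorname{Res}}

\title[Primitive ideals of the Sklyanin algebras]{The primitive ideals of the Sklyanin algebras at points of infinite order}
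\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $n$-dimensional Sklyanin algebras $Q_n(E,\tau)$ of Feigin and Odesskii are non-commutative deformations of the polynomial ring on $n$ variables that depend on a complex elliptic curve $E$ and a point $\tau\in E$. Their representation theory was worked out in the 1990s for $n=3$ and $n=4$.

This paper classifies the prime and primitive ideals of $Q_n(E,\tau)$ for every $n\ge 3$ and every $\tau$ of infinite order. When $n$ is odd, a prime ideal either is generated by central elements or belongs to a finite chain that quantizes the secant varieties of $E\subseteq\PP^{n-1}$. When $n$ is even there are also four infinite series of exceptional graded primes, each contained in a one-parameter family of maximal ideals.

It follows that these algebras satisfy the Dixmier--Moeglin equivalence, and that $Q_n(E,\tau)$ has a non-trivial finite dimensional simple module only when $n=4$.
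\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
This paper determines the prime and primitive ideals of the Sklyanin algebra $Q=Q_n(E,\tau)$, also denoted $Q_{n,1}(E,\tau)$. Throughout, $n\ge3$ and $\tau$ is a point of infinite order on a complex elliptic curve $E$. We write $\fZ$ for the center of $Q$ and $\fZ_+$ for its part of positive degree. The group $\CC^\times$ acts on $Q$ through the grading.

\begin{theorem}\label{thm.main}
\leavevmode
\begin{enumerate}
\item $\fZ$ is a polynomial ring on one element $\Omega$ of degree $n$ if $n$ is odd, and on two elements of degree $n/2$ if $n$ is even. The algebra $Q$ is a free $\fZ$-module.
\item If $\fp$ is a prime ideal of $\fZ$, then $\fp Q$ is a prime ideal of $Q$.
\item The prime ideals that contain $\fZ_+$ form a chain
$$Q_{\ge1}=J_0\supset J_1\supset\cdots\supset J_{\lfloor (n-1)/2\rfloor}=\fZ_+Q,$$
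and $Q/J_q$ is a graded domain of Gelfand--Kirillov dimension $2q$.
\item If $n$ is odd, there are no other prime ideals.
\item Suppose $n=2p$. Let $\Omega_x$, $x\in E$, be the parametrization of the pencil $\PP(\fZ_p)$ in \S\ref{ssect.top}. Call $\Omega_x$ exceptional if $2x=(p-1-m)n\tau$ for some integer $m\ne0$. For each exceptional $\Omega_x$ there is exactly one graded prime $P_x\supsetneq\Omega_xQ$ that does not contain $\fZ_+$, and $\GK Q/P_x=n-3$. The primes not listed in {\rm(2)} and {\rm(3)} are the $P_x$ and, for each $P_x$, a single $\CC^\times$-orbit of maximal ideals containing it.
\item For a prime ideal $P$ the following are equivalent: $P$ is primitive; $P$ is rational; $P$ is locally closed in $\operatorname{Spec}Q$; $P\cap\fZ$ is a maximal ideal of $\fZ$.
\end{enumerate}
\end{theorem}

The integers $m$ and $-m$ in (5) give the same four members of the pencil. When $n$ is odd, the primitive ideals are the $J_q$ and the maximal ideals $(\Omega-c)Q$, $c\in\CC^\times$.

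\begin{corollary}\label{cor.fd}
If $n\ne4$, the only finite dimensional simple $Q$-module is $Q/Q_{\ge1}$.
\end{corollary}

\subsection{}
Sklyanin discovered the algebras with four generators and constructed finite dimensional representations of them \cite{Skl}. Feigin and Odesskii defined $Q_n(E,\tau)$ for all $n$ \cite{FO89}. The cases $n=3$ and $n=4$ of the theorem are not new: see \cite{ATV} for the first and \cite{LS,SS,VdB} for the second. In those cases $E$ is a complete intersection in $\PP^{n-1}$, so one passes from $Q$ to a twisted homogeneous coordinate ring of $E$ by factoring out central elements. This fails for $n\ge5$. Tate and Van den Bergh established the homological properties of $Q$ for all $n$ \cite{TV}, but its representation theory for $n\ge5$ is described as a mystery in \cite[\S1.2]{CKS1}. We know of no earlier classification of the primitive ideals for any $n\ge5$.

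\subsection{Symplectic leaves}
The theorem is what the orbit method suggests. The symplectic leaves of the semi-classical limit of $Q$ on $\PP^{n-1}$ are described in \cite{FO98,CKS3} by means of secant varieties. The ideal $J_q$ corresponds to the cone over the $q$-th secant variety of $E$, which has dimension $2q$. When $n$ is even there are four special leaves of dimension $n-4$, and each corresponds to a series of ideals $P_x$ indexed by $m\ge1$. In the same way, the origin in $\mathfrak{sl}_2^*$ corresponds to the series of finite dimensional simple $\mathfrak{sl}_2$-modules. Our proofs do not use Poisson geometry.

\subsection{Centers}
Chirvasitu and Smith give a direct proof that Sklyanin's two quadratic elements are central when $n=4$ \cite[\S6]{CS}. The statement about the generators of $\fZ$ for general $n$ is due to Feigin and Odesskii \cite{FO98}. We prove it here because we also need to know that these elements generate the smallest $J_q$.

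\subsection{The method}
Section \ref{sect.alg} recalls Feigin and Odesskii's homomorphisms $\varphi_p$ from $Q$ to difference operators in $p$ variables \cite[\S2]{Od}. The kernel of $\varphi_p$ is $J_p$. In Section \ref{sect.lin} we localize the image of $\varphi_p$ over the symmetric power $S^pE$ and obtain graded-simple rings. These are elliptic relatives of Galois orders \cite{FuO} and quantized Coulomb branches \cite{BFN}.

The main task is to transfer this simplicity to $Q$. When $p<n/2$ we use a twisted homogeneous coordinate ring of $S^pE$ that is a \emph{subalgebra} of $Q/J_p$ (Section \ref{sect.chain}). When $p=\lceil n/2\rceil$ we use explicit translation operators (Section \ref{sect.center}). They are modelled on the translation functors for $\mathfrak{sl}_2$, whose analogue for $n=4$ is due to Van den Bergh \cite{VdB}. The ideals $P_x$ are found in Section \ref{sect.exc} using a kernel function of a kind familiar from elliptic hypergeometric theory \cite{KN,Ra}.

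\subsection{Some questions}
We do not treat points of finite order, or the algebras $Q_{n,k}(E,\tau)$ with $k>1$. Are the primitive ideals of the latter described by their symplectic leaves together with primitive ideals of the enveloping algebras $U(\mathfrak{sl}_m)$?

\section{The algebras $Q_n(E,\tau)$ and difference operators}\label{sect.alg}

\subsection{Notation}
Write $E=\CC/\Lambda$, lift $\tau$ to $\CC$, and set $h=n\tau$. Let $\theta$ be the odd Jacobi theta function, which has simple zeros exactly on $\Lambda$. A meromorphic function has {\sf type} $(m,c)\in\ZZ\times\CC$ if it has the same multipliers under $\Lambda$ as $\theta(z)^{m-1}\theta(z-c)$. Types add under multiplication, and functions of type $(0,0)$ are elliptic. If $f$ has type $(m,c)$, then $f(z-s)$ has type $(m,c+ms)$ and $f(-z)$ has type $(m,-c)$. For $m\ge1$, the entire functions of type $(m,c)$ form an $m$-dimensional space $\Theta(m,c)$. We set
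$$V=\Theta(n,0),\qquad V_d=\Theta(n,(d-1)h),\qquad \omega(z,w)=\frac{\theta(z-w-h)}{\theta(z-w)}.$$
A product of vector spaces always means the span of the products. A graded ring is {\sf graded-simple} if it has no non-zero proper graded ideal.

\subsection{The definition}
We identify $f_1\otimes\cdots\otimes f_d\in V^{\otimes d}$ with $\prod_a f_a(z_a-2(a-1)\tau)$. If $\Phi\in\wedge^dV_d$, viewed as an antisymmetric function, then
$$\Phi^\sharp:=\Phi\prod_{a<b}\omega(z_b,z_a)$$
is entire, and a comparison of types shows that it lies in $V^{\otimes d}$. The Sklyanin algebra is $Q=TV/(\Rel)$, where $\Rel=(\wedge^2V_2)^\sharp$. See \cite[\S3]{CKS1} for the equivalence with other definitions, up to the immaterial sign of $\tau$. We use the following result of Tate and Van den Bergh.

\begin{theorem}[\cite{TV}]\label{thm.TV}
$Q$ is a noetherian Koszul domain with Hilbert series $(1-t)^{-n}$. It is Auslander regular and Cohen--Macaulay.
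\end{theorem}

For $F\in V^{\otimes d}$, the function $F\prod_{a<b}\omega(z_a,z_b)$ has type $(n,(d-1)h)$ in each variable. Let $\Sh(F)$ be its sum over all permutations of the variables. The simple poles on the diagonals cancel, so $\Sh(F)\in\Sym^dV_d$. The map $\Sh$ kills the ideal $(\Rel)$ because $\omega(z_1,z_2)F$ is antisymmetric for $F\in\Rel$. We also apply $\Sh$ to tensors of meromorphic functions of type $(n,0)$.

The next two lemmas are due in substance to Feigin and Odesskii; see \cite[\S2]{Od}.

\begin{lemma}\label{lem.sh}
If $f\ne0$ is meromorphic of type $(n,(d-1)h)$, then $f(z_1)\cdots f(z_d)=\Sh(f_1\otimes\cdots\otimes f_d)$ for some $f_a$ of type $(n,0)$ such that $f_a(z-2(a-1)\tau)$ has poles only where $f$ does. Consequently $\Sh$ identifies $Q_d$ with $\Sym^dV_d$.
\end{lemma}
\begin{proof}
Write $f=g(z)\theta(z-c)$, where $c$ is a zero of $f$, and define $f_a$ by
$$f_a(z-2(a-1)\tau)=g(z)\,\theta(z-c-(2a-1-d)h).$$
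Then $\Sh(f_1\otimes\cdots\otimes f_d)$ is $\prod g(z_a)$ times an entire function of type $(1,c)$ in each variable, so it is a constant multiple of $\prod f(z_a)$. At $(u,u+h,\ldots,u+(d-1)h)$ only the identity permutation contributes, because $\omega(z+h,z)=0$. That term is non-zero for general $u$, so the constant is non-zero. The functions $\prod f(z_a)$ with $f\in V_d$ span $\Sym^dV_d$, and Theorem \ref{thm.TV} gives the last assertion.
\end{proof}

In particular, $\Rel$ is the kernel of $\Sh$ on $V^{\otimes2}$. It follows that $(\wedge^dV_d)^\sharp$ is contained in $W_d:=\bigcap_a V^{\otimes a}\otimes\Rel\otimes V^{\otimes d-a-2}$.

\subsection{Difference operators}
Let $1\le p<n$, and let $\FF$ be the field of meromorphic functions of $u\in\CC^p$. Let $\fD$ be the skew Laurent ring $\FF[T_1^{\pm1},\ldots,T_p^{\pm1},Z^{\pm1}]$ in which the variables commute with each other, $T_i$ shifts $u_i$ by $h$, and $Z$ shifts every $u_j$ by $\tau$. It is a noetherian domain, graded by $\deg T_i=1$ and $\deg Z=0$. Coefficients are written on the left. Set
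$$T=T_1\cdots T_p,\qquad \ve=TZ^{-2p},\qquad \zeta=TZ^{-n},$$
$$A(f)=\sum_i\frac{f(u_i)}{\prod_{l\ne i}\theta(u_i-u_l)}\,T_i,\qquad B(f)=\sum_i\frac{f(u_i)}{\prod_{l\ne i}\theta(u_i-u_l)}\,T_i^{-1},\qquad \varphi(f)=A(f)Z^{-2}.$$
The element $\zeta$ is central. We write $s_i\in\CC^p$ for the vector by which $T_iZ^{-2}$ shifts $u$. For $a\in\NN^p$, let $z^a$ be the list of the $|a|$ points $u_i+kh$, $0\le k<a_i$.

\begin{lemma}\label{lem.phi}
If $f_1,\ldots,f_d$ have type $(n,0)$ and $F=\Sh(f_1\otimes\cdots\otimes f_d)$, then
$$\varphi(f_1)\cdots\varphi(f_d)=\sum_{|a|=d}F(z^a)\,c_a\,T^aZ^{-2d},$$
where $c_a$ does not depend on the $f_k$ and is a non-zero constant times a product of factors $\theta(u_i-u_l+kh)^{\pm1}$ with $i\ne l$.
\end{lemma}
\begin{proof}
The coefficient of $T^aZ^{-2d}$ is a sum over the words in which each letter $i$ occurs $a_i$ times. These words correspond to the orderings $(z_1,\ldots,z_d)$ of $z^a$ in which each $u_i+kh$ precedes $u_i+(k+1)h$, that is, to the orderings for which $\prod_{k<k'}\omega(z_k,z_{k'})\ne0$. A word contributes $(f_1\otimes\cdots\otimes f_d)(z_1,\ldots,z_d)$ times a weight coming from the denominators. Interchanging two adjacent distinct letters, with points $z$ and $w$, replaces the factor $\theta(z-w)^{-1}\theta(w-z-h)^{-1}$ in the weight by $\theta(w-z)^{-1}\theta(z-w-h)^{-1}$. This multiplies the weight by $\omega(w,z)/\omega(z,w)$. Hence the weight divided by $\prod_{k<k'}\omega(z_k,z_{k'})$ is independent of the word. This quotient is $c_a$.
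\end{proof}

Thus $\varphi=\varphi_p$ extends to a homomorphism $Q\to\fD$. We define $J_p=\ker\varphi_p$ and $J_0=Q_{\ge1}$. Each $Q/J_p$ is a domain. By Lemma \ref{lem.phi}, an element $q$ lies in $J_{p-1}$ if and only if $\varphi_p(q)$ is {\sf divisible by $T$}, meaning that every $T^a$ occurring in it has all $a_i>0$. In particular, $J_p\subseteq J_{p-1}$.

\subsubsection{}
Let $\Delta_d=\prod_{a\ne b}\theta(z_a-z_b-h)$. Let $\cN_d$ be the line bundle on $S^dE$ whose sections are the symmetric functions $N$ such that $\Delta_dN$ has type $(n,(d-1)h)$ in each variable. It has the rational sections
\begin{equation}\label{eq.N}
N=f(z_1)\cdots f(z_d)\,g(z_1+\cdots+z_d),
\end{equation}
where $f$ has type $(n-2d,c)$ and $g$ has type $(2,(d-1)h-c)$ for some $c$. The function $\Delta_d$ vanishes at $z^a$ if some $a_i\ge2$. Computing $c_a$ for the remaining $a$ gives
\begin{equation}\label{eq.minuscule}
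\varphi(\Delta_dN)=\sum_{I\subseteq\{1,\ldots,p\},\ |I|=d}\ \frac{N(u_I)}{\prod_{i\in I,\,l\notin I}\theta(u_i-u_l)}\Big(\prod_{i\in I}T_i\Big)Z^{-2d}.
\end{equation}
We write $S=S^pE$ and $\cN=\cN_p$. Thus $\varphi(\Delta_pN)=N\ve$. The operator $\ve$ induces an automorphism $\sigma$ of $S$, namely translation of every coordinate by $(n-2p)\tau$.

\subsection{Restriction to hyperplanes}
Suppose $p\ge2$. Write $|u|=\sum u_i$. For $x\in\CC$, let $\Pi_x=\{|u|=x\}$ and let $S_x$ be its image in $S$. Set
$$\ell_y=\prod_i\theta(y-u_i),\qquad \cG=\operatorname{span}\{\ell_y\;|\;y\in\CC\}.$$
As a function of $y$, $\ell_y$ lies in $\Theta(p,|u|)$. This identifies $S_x$ with the space $\PP^{p-1}$ of lines in $\Theta(p,x)$, and identifies $\cG|_{\Pi_x}$ with $H^0(\cO(1))=\Theta(p,x)^*$.

We restrict an operator to $\Pi_x$ by restricting its coefficients, and write $\varphi_x(q)$ for the restriction of $\varphi(q)$. Suppose all monomials in $b$ change $|u|$ by the same amount $s$. Then the restriction of $bb'$ to $\Pi_x$ is determined by those of $b$ to $\Pi_x$ and of $b'$ to $\Pi_{x+s}$, and it is non-zero if they are. Products of restricted operators are understood in this sense. When working on $\Pi_x$ we use $\FF$ for its field of meromorphic functions. If $n=2p$, then $\varphi(Q)$ preserves $|u|$, so $\varphi_x$ is a homomorphism to a domain.

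Since $p<n$, any $p$ distinct points of $E$ impose independent conditions on $V$. By induction on $d$ we obtain, both on $\CC^p$ and on $\Pi_x$,
\begin{equation}\label{eq.span}
\FF\varphi(Q_d)=\bigoplus_{a\in\NN^p,\ |a|=d}\FF\,T^aZ^{-2d}.
\end{equation}

\section{Linear modules, flat families and localization}\label{sect.lin}

\subsection{The family of linear modules}
For an effective divisor $D$ on $E$, let $V(-D)$ be the subspace of $V$ vanishing on $D$, and let $M(D)=Q/V(-D)Q$. These modules are studied in \cite{LS,St,TV}. We include a proof of what we need about them as a family. Let $\cK_j$ be the vector bundle on $S$ with fibers $(\wedge^jV_j(-D))^\sharp$, and set
$$\cM=(\cO_S\otimes Q)/\cK_1Q.$$
Its fiber at $D$ is $M(D)$. The rule $\gamma\otimes q\mapsto\gamma\varphi(q)$ kills $\cK_1$, so it sends local sections of $\cM$ to operators.

\begin{proposition}\label{prop.lin}
\leavevmode
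\begin{enumerate}
\item Each $\cM_d$ is locally free of rank $\binom{d+p-1}{p-1}$. The map to operators is injective on the generic stalk of $\cM$, and of $\cM|_{S_x}$, even after extending scalars to $\FF$.
\item There is an exact sequence
\begin{equation}\label{eq.res}
0\to\cK_{n-p}\otimes Q(p-n)\to\cdots\to\cK_1\otimes Q(-1)\to\cO_S\otimes Q\to\cM\to0,
\end{equation}
and $\cK_j|_{S_x}$ is a direct sum of $\binom{n-p}{j}$ copies of $\cO(-j)$.
\item If $D,D'\in S$, every non-zero graded homomorphism from a shift of $M(D')$ to $M(D)$ is injective.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose $0\le\deg D\le n-2$ and $y\in E$. Let $\delta$ be a theta function with divisor $D$. Choose $\delta a\in V_2(-D)$ with $a(y)=1$. If $\delta b\in V_2(-D-(y))$, then the relation $(\delta a\wedge\delta b)^\sharp$, divided by $\delta(z_1)$ and evaluated at $z_1=y$, equals
$$\delta(z_2)\,b(z_2)\,\theta(z_2-y-h)/\theta(z_2-y).$$
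Every element of $\Theta(n,2h)$ that vanishes on $D+(y+h)$ arises in this way. Hence $V(-D)V(-D')\subseteq V(-D-(y))V$ in $Q$, where $D'$ is the translate of $D+(y+h)$ by $-2\tau$. We obtain an exact sequence
\begin{equation}\label{eq.ses}
M(D')(-1)\to M(D+(y))\to M(D)\to0.
\end{equation}

(1) Starting from $M(0)=\CC$, induction on $p$ gives $\dim M(D)_d\le\binom{d+p-1}{p-1}$ for all $D\in S$. By \eqref{eq.span}, the generic rank of $\cM_d$ is at least this number. So all fibers have this dimension, and the injectivity follows from \eqref{eq.span}.

(2) By (1), the first map in \eqref{eq.ses} is injective. If $\deg D=n-1$, then $M(D)=Q/fQ$ has a linear resolution because $Q$ is a domain. By descending induction, so does every $M(D)$. The $j$-th term of that resolution is generated by $W_j\cap(V(-D)\otimes V^{\otimes j-1})$. The Hilbert series shows that this space has dimension $\binom{n-p}{j}$. It contains the fiber of $\cK_j$, so equals it. Thus \eqref{eq.res} is exact on every fiber. On $S_x$ we have $V_j(-D)=\ell_z\,\Theta(n-p,(j-1)h-x)$, which gives the last assertion.

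(3) The module $M(D)$ has GK-dimension $p$ and projective dimension $n-p$, so it is Cohen--Macaulay. By the Auslander and Cohen--Macaulay properties of $Q$, its non-zero submodules have GK-dimension $p$ \cite{Lev}. The same holds for $M(D')$. Since $M(D')$ has multiplicity one, the kernel and the image cannot both be non-zero.
\end{proof}

From now on we regard sections of $\cM$ as operators.

\subsection{Localization}
Let $\Sigma$ be a countable subgroup of $E$ containing $\tau$. A {\sf $\Sigma$-point} of $\CC^p$, $E^p$, or $S$ is one whose coordinates lie in $\Sigma$ modulo $\Lambda$. A {\sf $\Sigma$-unit} is a function in $\FF$ that is holomorphic and non-zero at all $\Sigma$-points.

Let $K=\CC(E^p)$. Let $R_0\subseteq R_1$ be the rings of those functions in $K$ that are regular at all $\Sigma$-points and symmetric in $u_1,\ldots,u_p$, respectively in $u_2,\ldots,u_p$. Since $\CC$ is uncountable, every open subset of $S$ containing the $\Sigma$-points contains an affine one with the same property. Hence $R_0$ is a localization of an affine coordinate ring, and an ideal of $R_0$ with no common zero among the $\Sigma$-points is the unit ideal. The sections of $\cM$ that are regular at all $\Sigma$-points form
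$$\cB:=R_0\,\varphi(Q).$$

For $r\in R_1$, let $r_i$ be its image under a permutation taking $1$ to $i$. Choose $o\in E$ with $2o\notin\Sigma$. Then $\wp(z-o)$ is regular, injective, and unramified on $\Sigma$. Set $t_i=\wp(u_i-o)$ and $\pi_i=\prod_{l\ne i}(t_i-t_l)$, so that each $\theta(u_i-u_l)/(t_i-t_l)$ is a $\Sigma$-unit. Define $\beta^{(k)}\in R_1$ by $\prod_{l\ne1}(Y-t_l)=\sum_k\beta^{(k)}Y^k$. Then
\begin{equation}\label{eq.dual}
\sum_kt_i^k\beta^{(k)}_j=\delta_{ij}\pi_i,\qquad\text{so}\qquad r=\sum_kt_1^k\sum_j\frac{\beta^{(k)}_jr_j}{\pi_j}=\sum_k\beta^{(k)}\sum_j\frac{t_j^kr_j}{\pi_j}
\end{equation}
for $r\in R_1$. The inner sums lie in $R_0$, since they are symmetric with at most simple poles on the diagonals. In particular, the $\beta^{(k)}$ span $R_1$ over $R_0$.

Choose $f_0\in V$ with no zeros on $\Sigma$, and write $\varphi(f_0)=\sum\xi_i$ with $\xi_i\in\FF T_iZ^{-2}$.

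\begin{lemma}\label{lem.B}
\leavevmode
\begin{enumerate}
\item $\cB_1=\{\sum r_i\xi_i\;|\;r\in R_1\}=\{\sum\xi_ir_i\;|\;r\in R_1\}$. Moreover, $\cB$ is a ring and equals $\varphi(Q)R_0$.
\item There is a rational section $N$ of $\cN$ that is a $\Sigma$-unit and for which $e:=N\ve$ lies in $\cB$. One has $e\cB=\cB e$.
\item There are operators $\xi_i'$ and a unit $\nu\in R_1$ such that $\sum r_i\xi_i'\in\cB_{p-1}$ for all $r\in R_1$, and $\xi_i\pi_i\xi_i'=\nu_i\pi_i^{-1}e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Every divisor of degree $p$ imposes independent conditions on $V$. By Nakayama's lemma, the functions $(f/f_0)(u_1)$, $f\in V$, therefore span $R_1$ over $R_0$. So do their translates by $(2-n)\tau$. Thus $R_0\varphi(V)$ and $\varphi(V)R_0$ are the two displayed sets, which are equal because conjugation by $\xi_1$ preserves $R_1$. The rest follows.

(2) and (3). By (1), $\varphi(f)\in\cB$ whenever $f$ has type $(n,0)$ and no poles on $\Sigma$. Let $N$ be a section of $\cN_d$ over $S^d(E-\{o\})$. Then $\Delta_dN$ is a linear combination of products $\prod f(z_a)$ in which $f$ has poles only at $o$. By Lemmas \ref{lem.sh} and \ref{lem.phi}, the right-hand side of \eqref{eq.minuscule} lies in $\cB$.

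In \eqref{eq.N} take $f=\theta(z-o)^{n-2d}$, and take $g$ entire with no zeros on $\Sigma$. For $d=p$ we get $e$. For $d=p-1$ we get a sum $\sum\xi_i'$, where $\xi'_i$ is the term with $i\notin I$; if $p=1$ we take $\xi_1'=1$. We may also multiply $N$ by a symmetric polynomial in the $\wp(z_a-o)$. Hence $\sum_i\beta^{(k)}_i\xi_i'\in\cB$ for all $k$, and so $\sum r_i\xi_i'\in\cB$ for all $r\in R_1$.

The ring $K\cB$ contains the $\xi_i$ and $\xi_i'$. By Lemma \ref{lem.phi}, the coefficients of a fixed monomial in elements of $K\cB$ all have the same multipliers. So the functions $e\xi_1e^{-1}\xi_1^{-1}$ and $\nu:=\pi_1\xi_1\pi_1\xi_1'e^{-1}$ lie in $K$. They are $\Sigma$-units and are symmetric in $u_2,\ldots,u_p$, so they are units of $R_1$. This proves both parts.
\end{proof}

\begin{lemma}\label{lem.div}
On $S$, and on each $S_x$, let $\cM^+$ be the subsheaf of $\cM$ consisting of operators divisible by $T$. Then $\cM^+=\cN\ve\cM\cong\cN\otimes\sigma^*\cM$, with degrees raised by $p$. In particular, $\varphi(J_{p-1})\subseteq e\cB$.
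\end{lemma}
\begin{proof}
Let $\sum\gamma_j\varphi(F_j)$ be a local section of $\cM_p^+$. It equals $N\ve$, where $N=\sum\gamma_j(u)F_j(u)/\Delta_p(u)$. Suppose $p\ge2$. The coefficient of $T_1^2T_3\cdots T_p$ is zero, so $\sum\gamma_j(u)F_j(u_1,u_1+h,u_3,\ldots)=0$. Hence the numerator of $N$ vanishes where $u_2\equiv u_1+h$. By symmetry it vanishes on the divisor of $\Delta_p$, which is reduced on $\CC^p$ and on $\Pi_x$. So $N$ is regular, as it obviously is when $p=1$. Together with Lemma \ref{lem.B}(2), this gives $\cM_p^+=\cN\ve$.

The sheaf $\cM_p/\cM_p^+$ is torsion-free, so $\cN\ve$ is a sub-bundle of $\cM_p$ outside a set of codimension at least two. At a point $D$ outside that set, the multiplication map $\cN\otimes\sigma^*\cM\to\cM$ induces a non-zero map $M(\sigma D)(-p)\to M(D)$, which is injective by Proposition \ref{prop.lin}(3). A map of vector bundles on a smooth variety that is injective on fibers outside codimension two has torsion-free cokernel. Since $\cM^+$ contains the image and has the same rank in each degree, it equals the image.
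\end{proof}

\subsection{Simplicity of the localizations}
Let $C=\cB[e^{-1}]$. When $n=2p$ and $x\in\Sigma$, let $C_x$ be the restriction of $C$ to $\Pi_x$.

\begin{proposition}\label{prop.simple}
If $n\ne2p$, then $C$ is graded-simple. If $n=2p$, then $C_x$ is graded-simple.
\end{proposition}
\begin{proof}
In the second case all functions and operators below are restricted to $\Pi_x$. Let $I$ be a non-zero graded ideal and let $\fa=I\cap R_0$.

We first show that $\fa\ne0$. The space $KC$ contains a non-zero multiple of $T^aZ^{-2|a|}$ for every $a\in\ZZ^p$. Multiplying a non-zero homogeneous element of $I$ on the left by a suitable element of $C$, we therefore find $b\in I_0$ with non-zero constant term. Suppose $T^a$ occurs in $b$ and $a\ne0$. Translation by $ha$ is not a permutation of the coordinates, so some $\gamma\in R_0$ has $\gamma(u+ha)\ne\gamma(u)$. Let
$$\chi(Y)=\sum_k\chi_kY^k=\prod_{a'}\big(Y-\gamma(u+ha')\big)\in R_0[Y],$$
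where $a'$ runs over the permutations of $a$. Replacing $b$ by $\sum\chi_kb\gamma^k$ removes the term $T^a$, creates no new terms, and multiplies the constant term by $\chi(\gamma)\ne0$. Repeating this gives a non-zero function in $I$. It lies in $R_0$, because Lemma \ref{lem.div} shows that a multiple of $\ve^k$ in $\cB$ lies in $R_0e^k$.

Now let $\gamma\in\fa$ and $r\in R_1$. By \eqref{eq.dual} and Lemma \ref{lem.B}, $I$ contains
$$\sum_k\Big(\sum_ir_i\xi_it_i^k\Big)\gamma\Big(\sum_j\beta_j^{(k)}\xi_j'\Big)=\sum_ir_i\xi_i\gamma\pi_i\xi_i'=\Big(\sum_i\frac{r_i\nu_i\,\gamma(u+s_i)}{\pi_i}\Big)e.$$
Since $r$ is arbitrary and $\nu$ is a unit, \eqref{eq.dual} gives $\gamma(u+s_1)\in\fa R_1$. Hence the set of $\Sigma$-points at which $\fa$ vanishes is stable under translation by every $s_i$.

The Zariski closure of the semigroup generated by the $s_i$ in $E^p$ is a subgroup. The $s_i/\tau$ are the rows of the matrix $(n\delta_{ij}-2)$, and $\tau$ has infinite order. So that subgroup is $E^p$ if $n\ne2p$, and is $\{|u|=0\}$ if $n=2p$. As $\fa\ne0$, it has no common zero among the $\Sigma$-points. Thus $1\in\fa$.
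\end{proof}

\begin{corollary}\label{cor.local}
Let $I$ be a graded ideal of $Q$.
\begin{enumerate}
\item If $n\ne2p$ and $\varphi(I)\ne0$, there is an $r$ such that $\varphi(J_{p-1})^r\subseteq R_0\varphi(I)R_0$ for every $\Sigma$.
\item If $n=2p$ and $\varphi_x(I)\ne0$, the same holds on $\Pi_x$ for every $\Sigma$ containing $x$.
\end{enumerate}
\end{corollary}
\begin{proof}
For a fixed $\Sigma$, the ideal $R_0\varphi(I)R_0$ of $\cB$ contains some $e^r$, and hence $\varphi(J_{p-1})^r$. An exponent that works for $\Sigma$ also works for the subgroups of $\Sigma$. Every sequence of countable subgroups is contained in a countable subgroup, so the least exponents are bounded.
\end{proof}

The next lemma removes the denominators.

\begin{lemma}\label{lem.null}
Work either on $S$, with $L$ the space of sections of a very ample line bundle realized as symmetric theta functions, or on $\Pi_x$, with $L=\cG$. Let $b$ be an operator and $Y$ a space of operators, all of whose monomials change $|u|$ by the same amount. If $b\in R_0YR_0$ for all sufficiently large $\Sigma$, then $L^kbL^k\subseteq L^kYL^k$ for $k\gg0$. If $b\in R_0Y$ for all such $\Sigma$, then $L^kb\subseteq L^kY$ for $k\gg0$.
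\end{lemma}
\begin{proof}
The functions on the left and on the right live on varieties $X$ and $X'$. These are $S$ and $S$, or $S_x$ and a parallel fiber. The elements of $\Sym^kL\otimes\Sym^lL$ that carry $b$ into $L^kYL^l$ form, as $k$ and $l$ vary, a bigraded ideal containing the equations of $X\times X'$. Given $(D,D')\in X\times X'$, choose $\Sigma$ so that both are $\Sigma$-points and write $b=\sum\gamma_jy_j\gamma_j'$. There is a common denominator $g\in L^k$ for the $\gamma_j$ with $g(D)\ne0$, and likewise $g'$ for the $\gamma_j'$. Then $g\otimes g'$ lies in the ideal. So the ideal has no zeros, and the Nullstellensatz gives the first assertion. The second is proved in the same way.
\end{proof}

\section{The ideals $J_p$ for $p<n/2$}\label{sect.chain}

In this section $1\le p<n/2$. We set $\cT=H^0(S,\cN)\ve$, which lies in $\varphi(J_{p-1})$ by \eqref{eq.minuscule}.

\begin{lemma}\label{lem.mult}
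If $\cA$ and $\cA'$ are numerically equivalent to positive powers of $\cN$, then the multiplication map $H^0(\cA)\otimes H^0(\cA')\to H^0(\cA\otimes\cA')$ is surjective. The bundle $\cN$ is very ample.
\end{lemma}
\begin{proof}
We follow \cite{CKS2}. The sum map presents $S$ as the projectivization of a stable bundle $\mathcal E$ on $E$ of rank $p$ and degree one. The class $\mathsf D$ of the tautological bundle is that of the locus of divisors through a fixed point. Let $\mathsf F$ be the class of a fiber. By \eqref{eq.N}, $\cN$ has class $(n-2p)\mathsf D+2\mathsf F$, which is ample.

The direct image of a line bundle of class $a\mathsf D+b\mathsf F$ is $\Sym^a\mathcal E$ twisted by a line bundle of degree $b$. If $a\ge1$ and $b\ge2$, it is semistable of slope $a/p+b>2$, and so is globally generated. It is proved in \cite{CKS2} that multiplication of global sections is surjective for two globally generated semistable bundles on $E$ whose slopes satisfy $1/\mu+1/\mu'<1$. The map $\Sym^a\mathcal E\otimes\Sym^{a'}\mathcal E\to\Sym^{a+a'}\mathcal E$ splits, so the first assertion follows. An ample line bundle whose section ring is generated in degree one is very ample.
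\end{proof}

Thus $\cT^m=\ve^mH^0(\cA_m)$, where $\cA_m$ is a tensor product of $m$ translates of $\cN$. In other words, $\cT$ generates a twisted homogeneous coordinate ring of $S$.

\begin{proposition}\label{prop.chain}
If $I$ is a graded ideal that strictly contains $J_p$, then $I$ contains a power of $J_{p-1}$.
\end{proposition}
\begin{proof}
Let $L=H^0(\cN)$. By Corollary \ref{cor.local} and Lemma \ref{lem.null}, $L^k\cT^rL^k\subseteq L^k\varphi(I)L^k$ for some $r$ and $k$. By Lemma \ref{lem.mult},
$$\cT^{k+1}=\ve^{k+1}L'L^k=L^kL''\ve^{k+1},$$
where $L'$ and $L''$ are the spaces of sections of two line bundles numerically equivalent to $\cN$. Multiplying by $\ve^{k+1}L'$ on the left and by $L''\ve^{k+1}$ on the right gives
$$\cT^{2k+2+r}\subseteq\cT^{k+1}\varphi(I)\cT^{k+1}\subseteq\varphi(I).$$

By Lemmas \ref{lem.B}(2) and \ref{lem.div}, $\varphi(J_{p-1})^m\subseteq\ve^mH^0(\cA_m\otimes\cM)$. Since $\cA_m$ is numerically equivalent to $\cN^m$, Fujita's vanishing theorem \cite[Thm.~1.4.35]{Laz} gives $H^j(\cA_m\otimes\cK_j)=0$ for all $j\ge1$ when $m\gg0$. By \eqref{eq.res}, $H^0(\cA_m\otimes\cM)=H^0(\cA_m)\varphi(Q)$ for such $m$. Hence $\varphi(J_{p-1})^m\subseteq\cT^m\varphi(Q)\subseteq\varphi(I)$ for $m\gg0$.
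\end{proof}

For an ideal $P$ we write $P^*$ for the largest graded ideal contained in it. If $P$ is prime, so is $P^*$.

\begin{theorem}\label{thm.chain}
Let $1\le p<n/2$.
\begin{enumerate}
\item $\GK Q/J_p=2p$.
\item The graded quotient ring of $Q/J_p$ is simple, and its center is concentrated in degree zero.
\item The prime ideals containing $J_p$ are $J_0,\ldots,J_p$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) For $F\in Q_d$, each of the $O(d^{p-1})$ functions $F(z^a)$ is a theta function of fixed type and of order at most $nd$ in each $u_i$. So $\dim\varphi(Q_d)=O(d^{2p-1})$. On the other hand, \eqref{eq.span} shows that $\cT^d\varphi(Q_d)$ has dimension at least $h^0(\cA_d)\binom{d+p-1}{p-1}$, which grows like $d^{2p-1}$.

(2) Take two sections \eqref{eq.N} with the same $f$ and linearly independent $g$'s. Their ratio is a non-constant elliptic function $\gamma(|u|)$ that lies in the graded quotient ring. A homogeneous element $b$ of degree $d$ satisfies $b\gamma=\gamma_db$, where $\gamma_d=\gamma(|u|+d(n-2p)\tau)$. The $\gamma_d$ are pairwise distinct, which proves the assertion about the center. The map $b\mapsto b\gamma-\gamma_db$ removes the component of degree $d$ and no other. So every non-zero ideal contains a non-zero homogeneous element, which is a unit.

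(3) If $P\supseteq J_p$ is prime, Proposition \ref{prop.chain} and induction give $P^*=J_q$ for some $q\le p$. Then $P=P^*$, by (2) if $q\ge1$ and by the maximality of $J_0$ if $q=0$.
\end{proof}

\section{Central elements and translation operators}\label{sect.center}

For the rest of the paper $p=\lceil n/2\rceil$. Thus $p\ge2$, and $n$ is $2p-1$ or $2p$. We define
$$\lambda(x)=2x-(p-1)h.$$

\subsection{The ideal $J_{p-1}$}\label{ssect.top}
Suppose $n=2p$. For $g\in\Theta(2,(p-1)h)$, the element $\Delta_p\,g(z_1+\cdots+z_p)$ of $Q_p$ has image $g(|u|)\zeta$. Given $x$, we write $\Omega_x$ for such an element with $g\ne0$ and $g(x)=0$, and $\Omega_x'$ for one with $g(x)=1$. The line $\CC\Omega_x$ determines, and is determined by, the pair of points $\{x,(p-1)h-x\}$ of $E$. Interchanging these two points changes the sign of $\lambda$.

\begin{proposition}\label{prop.top}
Let $x\in\CC$.
\begin{enumerate}
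\item If $n$ is odd, then $\varphi_x$ is injective, $J_{p-1}=\Omega Q$ for a non-zero element $\Omega$ of degree $n$, and $\ve\in\cG\varphi(Q_p)$ on $\Pi_x$.
\item If $n$ is even, then $\ker\varphi_x=\Omega_xQ$ and $J_{p-1}=\Omega_xQ+\Omega_x'Q$. Both $\Omega_x$ and $\Omega_x'$ are central.
\end{enumerate}
\end{proposition}
\begin{proof}
We compute cohomology on $S_x=\PP^{p-1}$ from \eqref{eq.res}. By \eqref{eq.N}, $\cN|_{S_x}=\cO(n-2p)$, with local generators $\ell_y^{n-2p}$. Any $p-1$ coordinates are independent on $\Pi_x$, so Lemma \ref{lem.phi} shows that $J_{p-1}=\varphi_x^{-1}(H^0(S_x,\cM^+))$.

(1) The resolution involves $\cO(-j)$ for $0\le j\le p-1$, and its last bundle has rank one. Hence $H^0(\cM)=Q$, the map $H^0(\cO(1))\otimes Q\to H^0(\cM\otimes\cO(1))$ is surjective, and $H^0(\cM\otimes\cO(-1))\cong Q(1-p)$. The first fact gives the injectivity of $\varphi_x$. The second applies to $\ve$, which is a global section of $\cM_p\otimes\cO(1)$. By the third and Lemma \ref{lem.div}, $J_{p-1}\cong Q(1-2p)$ as a right module.

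(2) Now $0\le j\le p$, and we obtain an exact sequence $0\to Q(-p)\to Q\to H^0(\cM)\to0$. So $\ker\varphi_x=\Omega_xQ$. By Lemma \ref{lem.div}, $H^0(\cM^+)=\zeta\varphi_x(Q)$, which gives the description of $J_{p-1}$. The domain $Q/J_p$ has the proper quotient $Q/\Omega_xQ$, of GK-dimension $n-1$. So $\GK Q/J_p=n$, and $J_p=0$. Since $g(|u|)\zeta$ commutes with $\varphi(Q)$, both elements are central.
\end{proof}

\subsection{The operators $G$ and $H$}
Write $\lambda=\lambda(|u|)$. We define $G=\cG Z=Z\cG$ and
$$H=\begin{cases}B\big(\theta(z-\lambda)\big)\zeta&\text{if $n$ is odd,}\\[4pt]
\operatorname{span}\Big\{\ell_y\,B\Big(\dfrac{\theta(z-y-\lambda)}{\theta(z-y)}\Big)Z\zeta\;\Big|\;y\in\CC\Big\}&\text{if $n$ is even.}\end{cases}$$
They have degrees $0$ and $p-1$. When $n$ is even they change $|u|$ by $p\tau$ and $-p\tau$, and hence change $\lambda$ by $h$ and $-h$. We use the identities $Z\ell_y=\ell_{y-\tau}Z$ and
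\begin{equation}\label{eq.Al}
A(f)\ell_y=\ell_yA\Big(f(z)\frac{\theta(z-y+h)}{\theta(z-y)}\Big),\qquad B(f)\ell_y=\ell_yB\Big(f(z)\frac{\theta(z-y-h)}{\theta(z-y)}\Big).
\end{equation}

\begin{lemma}\label{lem.comm}
Let $f$ and $g$ be meromorphic functions such that $f(z)g(z+h)$ has type $(2p,\lambda(x)-h)$. Then, on $\Pi_x$,
$$[A(f),B(g)]=-\theta'(0)\theta(h)\sum\Res\frac{f(z)g(z+h)}{\ell_z\ell_{z+h}},$$
where the sum is over the poles of $f(z)g(z+h)$ in $E$.
\end{lemma}
\begin{proof}
The terms $T_iT_j^{-1}$ with $i\ne j$ cancel, because $\theta(u_i-u_j)\theta(u_j-u_i-h)=\theta(u_j-u_i)\theta(u_i-u_j+h)$. The constant term is $\theta'(0)\theta(h)$ times the sum of the residues of the displayed function at the points $u_i$ and $u_i-h$. That function is elliptic in $z$, so the sum of all its residues is zero.
\end{proof}

\begin{proposition}\label{prop.GH}
The following hold on every $\Pi_x$.
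\begin{enumerate}
\item $G\varphi(V)=\varphi(V)G$.
\item $GH$ and $HG$ are contained in $\varphi(Q_{p-1})$.
\item If $n$ is odd, then $H$ commutes with $\varphi(Q)$ and $\zeta\in G\varphi(Q_p)$.
\item Suppose $n$ is even. If $\lambda(x)\ne-h$ in $E$, then $\zeta\in\varphi(V)GH+GH\varphi(V)$. If $\lambda(x)\ne h$ in $E$, then $\zeta\in\varphi(V)HG+HG\varphi(V)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \eqref{eq.Al},
$$\varphi\big(V(-(y+2\tau))\big)\,\ell_yZ=\ell_{y+2\tau}Z\,\varphi\big(V(-(y+3\tau-h))\big).$$
So it suffices to show, for all $c$ and $x$, that the tensors $\ell_y\otimes f$ with $f(y+c)=0$ span $\Theta(p,x)^*\otimes V$. A functional that kills them is a linear map $\psi:V\to\Theta(p,x)$ such that $\psi(f)(y)=0$ whenever $f(y+c)=0$. A general $f$ has $n>p$ distinct zeros, so $\psi=0$.

(2) Use \eqref{eq.N} and \eqref{eq.minuscule} with $d=p-1$, and note that $\sum_{j\ne i}u_j=x-u_i$. This shows that $\varphi_x(Q_{p-1})$ contains
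$$\sum_i\frac{g(u_i)\prod_{j\ne i}f(u_j)}{\prod_{l\ne i}\theta(u_i-u_l)}\,T_i^{-1}TZ^{2-2p}$$
whenever $f\in\Theta(n-2p+2,c)$ and $g\in\Theta(2,c+\lambda+h)$. The spaces $GH$ and $HG$ are spanned by operators of this form, with $f$ and $g$ as follows:
$$\begin{array}{c|c|c|c}
&f&g\text{ for }GH&g\text{ for }HG\\ \hline
n\text{ odd}&\theta(z-y)&\theta(z-y)\theta(z-\lambda-h)&\theta(z-y-h)\theta(z-\lambda)\\
n\text{ even}&\theta(z-y)\theta(z-y')&\theta(z-y')\theta(z-y-\lambda-h)&\theta(z-y'-h)\theta(z-y-\lambda)
\end{array}$$

(3) The operator $\varphi(f)$ changes $\lambda$ by $-2\tau$. So on $\Pi_x$ we have $[\varphi(f),H]=[A(f),B(\theta(z-\lambda(x)))]Z^{-2}\zeta$, which is zero by Lemma \ref{lem.comm}. Since $\zeta=Z\ve$, the second assertion follows from Proposition \ref{prop.top}(1).

(4) Let $g=\theta(z-y-\lambda-h)/\theta(z-y)$ and $b_y=\ell_{y-h}\ell_yB(g)Z^2\zeta\in GH$. Choose $f\in V$ with $f(y)=0\ne f(y-h)$. Set $f_1=f\,\theta(z-y+2h)/\theta(z-y)$ and $f_2=f_1(z-2\tau)\in V$. By \eqref{eq.Al} and Lemma \ref{lem.comm},
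$$\varphi(f)b_{y-2\tau}-b_y\varphi(f_2)=\ell_{y-h}\ell_y[A(f_1),B(g)]\zeta=-\theta(h)\theta(\lambda+h)f(y-h)\,\zeta.$$

Next let $g=\theta(z-y-\lambda)/\theta(z-y-h)$ and $b_y=B(g)\ell_y\ell_{y+h}Z^2\zeta$, which lies in $HG$ by \eqref{eq.Al}. Choose $f\in V$ with $f(y+h)=0\ne f(y)$. Set $f_1=f\,\theta(z-y+h)/\theta(z-y-h)$ and $f_2=f_1(z-2\tau)\in V$. Then
$$\varphi(f)b_{y-2\tau}-b_y\varphi(f_2)=[A(f),B(g)]\ell_y\ell_{y+h}\zeta=\theta(h)\theta(\lambda-h)f(y)\,\zeta.$$
In each case the scalar is non-zero under the stated hypothesis.
\end{proof}

\begin{corollary}\label{cor.Omega}
If $n$ is odd, then $\varphi(\Omega)=\zeta H$ after rescaling $\Omega$. In particular, $\Omega$ is central.
\end{corollary}
\begin{proof}
On each $\Pi_x$, the operator $H\zeta$ lies in $HG\varphi(Q_p)\subseteq\varphi(Q_n)$ and is divisible by $T$. By Proposition \ref{prop.top}(1), $\varphi(\Omega)=c(|u|)\zeta H$ for a function $c$ without zeros or poles. Let $s=u_1+\cdots+u_{p-1}$. As a function of $u_p$, the coefficient of $T^2T_p^{-1}Z^{-2n}$ in $\zeta H$ has type $(2-p,(p-1)h-3s)$. For an element of $\varphi(Q_n)$, the word $(1,\ldots,p,1,\ldots,p-1)$ in the proof of Lemma \ref{lem.phi} shows that this coefficient has type
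$$(n,\,2(p-1)h)-(3(p-1),\,3s+(p-1)h),$$
which is the same. So $c$ is elliptic, hence constant.
\end{proof}

\subsection{Simplicity}
Define
$$(\widetilde H,w)=\begin{cases}(H\varphi(Q_p),\ \zeta H)&\text{if $n$ is odd,}\\(\varphi(V)H+H\varphi(V),\ \zeta)&\text{if $n$ is even.}\end{cases}$$
On $\Pi_x$ the operator $w$ is the image of $\Omega$, respectively of $\Omega_x'$. It commutes with $\widetilde H$.

\begin{lemma}\label{lem.inv}
On $\Pi_x$, the spaces $H^kG^k$, $\widetilde H^kG^k$, and $G^k\widetilde H^k$ are contained in $\varphi(Q)$ for all $k\ge1$. Moreover,
\begin{enumerate}
\item $w^k\in\widetilde H^kG^k$, except possibly when $n$ is even and $\lambda(x)\in\{h,2h,\ldots\}$ in $E$;
\item $w^k\in G^k\widetilde H^k$, except possibly when $n$ is even and $\lambda(x)\in\{-h,-2h,\ldots\}$ in $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k=1$ this follows from Proposition \ref{prop.GH}. In general write $\widetilde H^kG^k=\widetilde H^{k-1}(\widetilde HG)G^{k-1}$, move $\varphi(Q)$ past $G^{k-1}$ or $w$ past $\widetilde H^{k-1}$, and use induction. When $n$ is even, the middle factor is restricted to a hyperplane on which $\lambda=\lambda(x)-(k-1)h$. The other products are treated in the same way.
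\end{proof}

When $n$ is even we write
$$U_x=(Q/\Omega_xQ)[(\Omega_x')^{-1}]=\varphi_x(Q)[\zeta^{-1}].$$
The element $\Omega_x$ is exceptional exactly when $\lambda(x)\in\{\pm h,\pm2h,\ldots\}$ in $E$.

\begin{theorem}\label{thm.simple}
If $n$ is odd, then $Q[\Omega^{-1}]$ is graded-simple. If $n$ is even and $\Omega_x$ is not exceptional, then $U_x$ is graded-simple.
\end{theorem}
\begin{proof}
If $n$ is odd, choose any $x$. Let $I$ be a graded ideal of $Q$ that strictly contains $\ker\varphi_x$. By Corollary \ref{cor.local} and Lemma \ref{lem.null}, $\cG^kw^r\cG^k\subseteq\cG^k\varphi(I)\cG^k$ on $\Pi_x$ for some $r$ and $k$. Multiply by $\widetilde H^kZ^k$ on the left and by $Z^k\widetilde H^k$ on the right. Lemma \ref{lem.inv} gives
$$w^{2k+r}\in(\widetilde H^kG^k)\,\varphi(I)\,(G^k\widetilde H^k)\subseteq\varphi(I)$$
on some $\Pi_{x'}$, with $x'=x$ when $n$ is even. By Proposition \ref{prop.top}, $I$ contains a power of $\Omega$, respectively of $\Omega_x'$.
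\end{proof}

\section{The exceptional members of the pencil}\label{sect.exc}

In this section $n=2p$. We prove the following result.

\begin{theorem}\label{thm.exc}
If $\Omega_x$ is exceptional, then $U_x$ has exactly one non-zero proper graded ideal $P$. Its preimage $P_x$ in $Q$ is prime, and $\GK Q/P_x=n-3$.
\end{theorem}

\subsection{A reduction}
Replacing $x$ by $(p-1)h-x$ if necessary, we may assume that $\lambda(x)=-mh$ in $E$ with $m\ge1$. Write $U=U_x$ and $U'=U_{x+p\tau}$. By Proposition \ref{prop.GH}, the graded bimodules $UG=GU'$ and $U'HU$ form a Morita context between $U$ and $U'$, and both pairings are surjective if $m\ge2$. In that case the graded ideals of $U$ and $U'$ correspond. Corresponding quotients are Morita equivalent, so they have the same GK-dimension. Central localization also preserves GK-dimension. We may therefore assume from now on that
$$\lambda(x)=-h\quad\text{in }E.$$

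Then $U'$ is graded-simple by Theorem \ref{thm.simple}. If $I$ is a non-zero graded ideal of $U$, then $0\ne HIG\subseteq U'$, so $1\in U'HIGU'$. Therefore
\begin{equation}\label{eq.min}
GH\subseteq(GU'H)\,I\,(GU'H)\subseteq I.
\end{equation}
Since $\lambda(x)+h\in\Lambda$, the function $\chi=\theta(z-\lambda(x)-h)/\theta(z)$ is a constant times an exponential, and its translates are multiples of it. Hence
$$GH=\cG^2\delta\zeta\ \text{ on }\Pi_x,\qquad\text{where }\ \delta=B(\chi)Z^2.$$

\subsection{A kernel function}
Let $\Gamma$ be a non-zero meromorphic solution of $\Gamma(z+h)=\theta(z)\Gamma(z)$. Such an equation has a solution whenever its coefficient is meromorphic of finite order \cite{Wh}. For $c\in\ZZ$ and $u,v\in\CC^p$, set
$$k_c(u,v)=\prod_{i,j}\Gamma(u_i+v_j+(c+2)\tau)^{-1}.$$
Operators act on functions of $u$ by shifts, so $\zeta$ acts as the identity. A superscript $v$ indicates the action on the variables $v$. We have $Zk_c=Z^vk_c=k_{c+1}$ and
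\begin{equation}\label{eq.act}
\varphi(f)(\gamma k_c)=\sum_i\frac{f(u_i)\,\gamma(u+s_i,v)}{\prod_{l\ne i}\theta(u_i-u_l)\prod_j\theta(u_i+v_j+c\tau)}\;k_{c-2}.
\end{equation}

\begin{lemma}\label{lem.kernel}
\leavevmode
\begin{enumerate}
\item If $|u|=|v|$ and $f\in V$, then $\varphi(f)k_0=\varphi^v(f(-z))k_0$.
\item On $\Pi_{x'}\times\Pi_{x'-p\tau}$ we have $Hk_0=\theta(\lambda(x'))\,G^vk_0$.
\item Let $\alpha,\beta\in\ZZ$, and work on a product of hyperplanes with $|v|-|u|=(\alpha-\beta)p\tau$. If $\gamma$ is a rational section of $\cO(\alpha,\beta)$ on $\PP^{p-1}\times\PP^{p-1}$, then $\varphi(f)(\gamma k_{\alpha+\beta})=\gamma'k_{\alpha+\beta-2}$ for a rational section $\gamma'$ of $\cO(\alpha-1,\beta-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is the residue theorem for the elliptic function $f(z)/\big(\ell_z\prod_j\theta(z+v_j)\big)$.

(2) The function
$$\frac{\theta(z-y-\lambda(x'))\prod_j\theta(z+v_j+3\tau-h)}{\theta(z-y)\,\ell_z}$$
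is elliptic in $z$. By the residue theorem, the element of $H$ indexed by $y$ sends $k_0$ to $\theta(\lambda(x'))\prod_j\theta(y+v_j+3\tau-h)\,k_1$.

(3) Write $\gamma=\gamma_0\,\ell_y(u)^\alpha\ell_y(v)^\beta$ with $\gamma_0$ a rational function, and let $y'=y+2\tau$. The $i$-th summand in \eqref{eq.act} is $\theta'(0)\gamma_0(u+s_i,v)\ell_{y'}(u)^\alpha\ell_y(v)^\beta$ times the residue at $z=u_i$ of
$$\Big(\frac{\theta(z-y'+h)}{\theta(z-y')}\Big)^{\alpha}\frac{f(z)}{\ell_z(u)\prod_j\theta(z+v_j+(\alpha+\beta)\tau)}.$$
This function is elliptic in $z$, and it has the multipliers of $\cO(-1,-1)$ in $(u,v)$. So its residue has those multipliers too. The sum over $i$ is symmetric.
\end{proof}

Let $P$ be the span of the homogeneous elements $b\in U$ such that $bk_0=0$ on $\Pi_x\times\Pi_x$. It is a proper left ideal, and it is two-sided by Lemma \ref{lem.kernel}(1). Lemma \ref{lem.kernel}(2) with $x'=x+p\tau$ shows that $GH\subseteq P$. Thus $P\ne0$ and $\delta k_0=0$.

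\begin{proposition}\label{prop.max}
If $I$ is a graded ideal of $U$ not contained in $P$, then $I+P=U$.
\end{proposition}
\begin{proof}
For $\alpha+d\ge0$ and $\beta+d\ge0$, consider the space of functions
$$\cY(\alpha,\beta,d)=G^{\alpha+d}(G^v)^{\beta+d}I_dk_0\qquad\text{on }\ \Pi_{x-(\alpha+d)p\tau}\times\Pi_{x-(\beta+d)p\tau}.$$
The operators in $G$ and $G^v$ raise $\alpha$ and $\beta$, respectively, by one. By Proposition \ref{prop.GH}(1) and Lemma \ref{lem.kernel}(1), both $\varphi(V)$ and $\varphi^v(V)$ map $\cY(\alpha,\beta,d)$ to $\cY(\alpha-1,\beta-1,d+1)$.

Choose $b\in I\cap\varphi_x(Q_d)$ with $bk_0\ne0$. By Lemma \ref{lem.kernel}(3), $bk_0$ is $k_{-2d}$ times a rational section of $\cO(-d,-d)$. Clearing denominators with $G$ and $G^v$, we obtain an element $\gamma k_{\alpha+\beta}\in\cY(\alpha,\beta,d)$ in which $\gamma$ is a non-zero global section of $\cO(\alpha,\beta)$.

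Suppose $\alpha\ge1$. For $g\in\Theta(p,|u|+\alpha h)$, the function $g(z)\prod_j\theta(z+v_j+(\alpha+\beta)\tau)$ lies in $V\otimes\cG^v$. Using it in place of $f$ in \eqref{eq.act} produces $\gamma'k_{\alpha+\beta-2}$, where
$$\gamma'=\sum_i\frac{g(u_i)\,\gamma(u+s_i,v)}{\prod_{l\ne i}\theta(u_i-u_l)}.$$
This is a rational section of $\cO(\alpha-1,\beta)$. It has at most simple poles on the diagonals, so by symmetry it has none. Since $\alpha h\notin\Lambda$, evaluation at $u_1,\ldots,u_p$ is a bijection $\Theta(p,|u|+\alpha h)\to\CC^p$ for general $u$. So we can choose $g$ with $\gamma'\ne0$. After applying $Z^v$ we have an element of $\cY(\alpha-1,\beta,d+1)$ of the same form as before. We can lower $\beta$ in the same way. Eventually we find that $k_0\in\cY(0,0,N)$ for some $N\ge0$.

Now apply $H^N$. The values of $\lambda$ that occur in Lemma \ref{lem.kernel}(2) are $-Nh,\ldots,-h$, none of which is zero in $E$. Hence
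$$(G^v)^Nk_0=H^Nk_0\subseteq(G^v)^NH^NG^NI_Nk_0\subseteq(G^v)^NI_{Np}k_0.$$
Finally apply $(\widetilde H^v)^N$. Lemmas \ref{lem.inv}(1) and \ref{lem.kernel}(1) give $k_0\in I_{2Np}k_0=I_0k_0$. Thus $1\in I+P$.
\end{proof}

Let $Y_i=T_i^{-1}Z^2$. Then $\zeta^{-1}=Y_1\cdots Y_p$, and $\delta$ is a linear form in the $Y_i$ with non-zero coefficients. By \eqref{eq.span}, $\FF U$ is the ring of skew Laurent polynomials in the $Y_i$.

\begin{lemma}\label{lem.indep}
Fix $d\ge0$. The functions $Y^ak_0$ on $\Pi_x\times\Pi_x$, for $a\in\NN^p$ with $|a|=d$ and $a_p=0$, are linearly independent over $\FF$.
\end{lemma}
\begin{proof}
We have
$$Y^ak_0/k_{2d}=\prod_{i<p}\prod_{r=1}^{a_i}\prod_{j=1}^p\theta\big(u_i+v_j+(2d+2)\tau-rh\big).$$
Given an index $a'$, put $v_j=-u_j-(2d+2)\tau+(a_j'+1)h$ for $j<p$, and let $v_p$ be determined by $|v|=x$. The product vanishes if some $a_i>a_i'$, and so it vanishes whenever $a\ne a'$. When $a=a'$ its factors are non-zero constants, or have the form $\theta(u_i-u_j+c)$ with $i\ne j$, or $\theta(u_i+u_1+\cdots+u_{p-1}+c)$. None of these is identically zero.
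\end{proof}

\begin{proposition}\label{prop.min}
Every non-zero graded ideal $I$ of $U$ contains $P$.
\end{proposition}
\begin{proof}
Let $b\in P$ be homogeneous. After multiplying by a power of $\zeta$, it is a homogeneous polynomial in the $Y_i$. Division by $\delta$ gives $b=b'\delta+b''$, where $b''$ does not involve $Y_p$. Then $b''k_0=0$, so $b''=0$ by Lemma \ref{lem.indep}. By \eqref{eq.min}, $\delta\in\FF I$. Hence $P\subseteq\FF I$. By Proposition \ref{prop.lin}(1), it follows that $P\subseteq\CC(S_x)I$.

Fix $\Sigma$ containing $x$, and restrict $R_0$ to $\Pi_x$, so that $C_x=R_0U$. Since $P$ is a finitely generated right ideal, there is a non-zero $\gamma\in R_0$ with $\gamma P\subseteq R_0I$. Thus $\gamma$ annihilates the graded left $C_x$-module $R_0(P+I)/R_0I$. That module is zero because $C_x$ is graded-simple. So $P\subseteq R_0I$ for every such $\Sigma$.

For homogeneous $b\in P$, Lemma \ref{lem.null} now gives $G^kb\subseteq G^kI$ for some $k$. By Lemma \ref{lem.inv}(1), $\zeta^kb\in\widetilde H^kG^kI\subseteq I$.
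\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.exc}]
The first assertion follows from Propositions \ref{prop.max} and \ref{prop.min}. A maximal graded ideal of a $\ZZ$-graded ring is prime, so $P_x$ is prime.

The ideal $P_x+\Omega_x'Q$ contains $J_{p-1}$. By Theorem \ref{thm.chain}, $J_q^r\subseteq P_x+\Omega_x'Q\subseteq J_q$ for some $q\le p-1$ and some $r$. Since $\Omega_x'$ is regular modulo $P_x$, we get $\GK Q/P_x=2q+1$. As $Q/P_x$ is a proper quotient of the domain $Q/\Omega_xQ$, which has GK-dimension $2p-1$, we have $q\le p-2$.

For the reverse inequality, consider the graded $\FF$-vector space $M=\FF\varphi_x(Q)/\FF\varphi_x(P_x)$. It is a quotient of the space of polynomials in the $Y_i^{-1}$. The monomials $\zeta^dY^a$, with $a$ as in Lemma \ref{lem.indep}, are independent in $M$. So
$$\dim_\FF M_{(p-1)d}\ge\tbinom{d+p-2}{p-2}.$$

On the other hand, $\FF\varphi_x(J_q)$ contains every square-free monomial of degree $q+1$. To see this, use \eqref{eq.minuscule} with $d=q+1$. The function $f$ in \eqref{eq.N} then has order $2(p-q-1)$. For a general point $u$ and a given subset $I$, we can choose $f$ to vanish at exactly those $u_l$ with $l\notin I$, and this isolates the term indexed by $I$. It follows that $M/\zeta M$ is spanned by monomials in which at most $q$ exponents are $\ge r$. Hence $\dim_\FF M_d=O(d^q)$, and $q\ge p-2$.
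\end{proof}

\section{The prime and primitive ideals}

We use two standard results. The first is the stratification theorem \cite[Thm.~II.2.13]{BG}: if $P_0$ is a graded prime of $Q$, then extension and contraction give an inclusion-preserving bijection between the primes $P$ with $P^*=P_0$ and the primes of the center $F(P_0)$ of the graded quotient ring of $Q/P_0$. Every non-zero homogeneous element of $F(P_0)$ is a unit. The second is that, in a noetherian $\CC$-algebra of countable dimension, locally closed primes are primitive and primitive ideals are rational \cite[\S II.7]{BG}.

\begin{lemma}\label{lem.strata}
Let $(P_0,\Omega')$ be $(0,\Omega)$ if $n$ is odd. Let it be $(\Omega_xQ,\Omega_x')$ or $(P_x,\Omega_x')$ if $n$ is even.
\begin{enumerate}
\item The non-graded primes $P$ with $P^*=P_0$ are pairwise incomparable and form one $\CC^\times$-orbit. Each contains $\Omega'-c$ for some $c\ne0$, and each $c$ occurs for only finitely many $P$.
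\item If $P_0$ is $0$ or $\Omega_xQ$, these primes are the ideals $P_0+(\Omega'-c)Q$, $c\in\CC^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Theorems \ref{thm.simple} and \ref{thm.exc}, the ring $R=(Q/P_0)[\Omega'^{-1}]$ has a smallest non-zero graded ideal. Fix $a\ne0$ in it. If $z\in F(P_0)_0$, then $\{b\in R\;|\;zb\in R\}$ is a non-zero graded ideal, so $za\in R$. Thus the field $F(P_0)_0$ has countable dimension over $\CC$, and so equals $\CC$. Hence $F(P_0)=\CC[z^{\pm1}]$ with $\deg z>0$, and $\Omega'$ is a scalar multiple of a power of $z$. This proves (1).

(2) Here $Q/P_0$ is a domain. Multiplying $z$ by a power of $\Omega'$ gives a central element $ab^{-1}$, where $a,b\in Q/P_0$ are homogeneous and not divisible by $\Omega'$. The identities $aqb=bqa$, $q\in Q$, pass to the domain $Q/(P_0+\Omega'Q)=Q/J_{p-1}$. They show that $ab^{-1}$ is central in its graded quotient ring. By Theorem \ref{thm.chain}(2), $\deg a=\deg b$. So we may take $z=\Omega'$.

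The ring $Q/(P_0+(\Omega'-c)Q)$ is graded modulo $\deg\Omega'$, and its components can be identified with those of the domain $R$. So every non-zero homogeneous element of $Q/P_0$ is regular on it. Hence $P_0+(\Omega'-c)Q$ is the contraction of its extension to the graded quotient ring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
(1) By Proposition \ref{prop.top} and Corollary \ref{cor.Omega}, $J_{p-1}$ is generated by a central sequence, either $\Omega$ or $\Omega_x,\Omega_x'$. The sequence is regular because $Q$ and $Q/\Omega_xQ$ are domains. So it generates a polynomial ring over which $Q$ is free. By Theorem \ref{thm.chain}(2), $Q/J_{p-1}$ has center $\CC$. Dividing by the members of the sequence in turn, and using induction on the degree, shows that they generate $\fZ$.

(3) Since $\fZ_+Q=J_{p-1}$, this is Theorem \ref{thm.chain}.

(2), (4), and (5). Let $P$ be a prime that does not contain $\fZ_+$. If $n$ is odd, then $P^*=0$ by Theorem \ref{thm.simple}, and Lemma \ref{lem.strata} completes the proof.

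Suppose $n$ is even. If $P$ contains some $\Omega_x$, then $P^*$ is $\Omega_xQ$ or $P_x$ by Theorems \ref{thm.simple} and \ref{thm.exc}, and Lemma \ref{lem.strata} lists the possibilities for $P$. The list shows that the non-graded primes with $P^*=P_x$ are maximal. It also shows that $\fm Q$ is maximal if $\fm$ is a maximal ideal of $\fZ$ containing no exceptional $\Omega_x$.

It remains to treat the case in which $\fp=P\cap\fZ$ contains no $\Omega_x$. The zero locus $X\subseteq\CC^2$ of $\fp$ is then irreducible, has positive dimension, and lies in no line through the origin. Suppose there is an element $q\in P-\fp Q$. Since $Q$ is free over $\fZ$, we have $q\notin\fm Q$ for all $\fm$ in a dense open subset of $X$. Therefore $P+\fm Q=Q$ for all $\fm$ outside a countable union of proper closed subsets of $X$. But $Q/P$ is an increasing union of countably many finitely generated torsion-free $\fZ/\fp$-modules $M_j$ containing $1$. For each $j$, we have $1\notin\fm M_j$ for all $\fm$ in a dense open subset of $X$. As $X$ is not a countable union of proper closed subsets, this is a contradiction. So $P=\fp Q$.

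Conversely, let $\fp$ be a prime of $\fZ$ containing no $\Omega_x$. By freeness, $\fp Q\cap\fZ=\fp$. An ideal of $Q$ that is maximal among those meeting $\fZ$ in $\fp$ is prime, so it equals $\fp Q$.

(6) The classification shows that only finitely many primes lie over each maximal ideal of $\fZ$. Such primes are therefore locally closed, hence primitive, hence rational. If $P$ is rational, then the center of $Q/P$ is $\CC$, so $P\cap\fZ$ is maximal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.fd}]
Let $P$ be a prime of finite codimension. Then $Q/P^*$ embeds in $(Q/P)[t]$, so $\GK Q/P^*\le1$. By Theorem \ref{thm.main}, either $P^*=J_0$, or $n=4$ and $P^*$ is one of the $P_x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATV} M. Artin, J. Tate, and M. Van den Bergh, \emph{Modules over regular algebras of dimension 3}, Invent. Math. 106 (1991), 335--388.

\bibitem{BFN} A. Braverman, M. Finkelberg, and H. Nakajima, \emph{Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).

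\bibitem{BG} K. A. Brown and K. R. Goodearl, \emph{Lectures on algebraic quantum groups}, Birkh\"auser, 2002.

\bibitem{CKS1} A. Chirvasitu, R. Kanda, and S. P. Smith, \emph{Feigin and Odesskii's elliptic algebras}, arXiv:1812.09550.

\bibitem{CKS2} A. Chirvasitu, R. Kanda, and S. P. Smith, \emph{Maps from Feigin and Odesskii's elliptic algebras to twisted homogeneous coordinate rings}, arXiv:1908.06525.

\bibitem{CKS3} A. Chirvasitu, R. Kanda, and S. P. Smith, \emph{The symplectic leaves for the elliptic Poisson bracket on projective space defined by Feigin-Odesskii and Polishchuk}, arXiv:2210.13042.

\bibitem{CS} A. Chirvasitu and S. P. Smith, \emph{Some algebras having relations like those for the 4-dimensional Sklyanin algebras}, arXiv:1702.00377.

\bibitem{FO98} B. L. Feigin and A. V. Odesskii, \emph{Vector bundles on elliptic curve and Sklyanin algebras}, arXiv:q-alg/9509021.

\bibitem{FuO} V. Futorny and S. Ovsienko, \emph{Galois orders in skew monoid rings}, J. Algebra 324 (2010).

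\bibitem{KN} Y. Kajihara and M. Noumi, \emph{Multiple elliptic hypergeometric series: an approach from the Cauchy determinant}, Indag. Math. 14 (2003).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Lev} T. Levasseur, \emph{Some properties of non-commutative regular graded rings}, Glasgow Math. J. 34 (1992).

\bibitem{LS} T. Levasseur and S. P. Smith, \emph{Modules over the 4-dimensional Sklyanin algebra}, Bull. Soc. Math. France 121 (1993), 35--90.

\bibitem{Od} A. V. Odesskii, \emph{Elliptic algebras}, arXiv:math/0303021.

\bibitem{FO89} A. V. Odesskii and B. L. Feigin, \emph{Sklyanin's elliptic algebras}, Funct. Anal. Appl. 23 (1989).

\bibitem{Ra} E. M. Rains, \emph{Transformations of elliptic hypergeometric integrals}, Ann. of Math. 171 (2010).

\bibitem{Skl} E. K. Sklyanin, \emph{Some algebraic structures connected with the Yang--Baxter equation}, Funct. Anal. Appl. 16 (1982) and 17 (1983).

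\bibitem{SS} S. P. Smith and J. M. Staniszkis, \emph{Irreducible representations of the 4-dimensional Sklyanin algebra at points of infinite order}, J. Algebra 160 (1993).

\bibitem{St} J. M. Staniszkis, \emph{Linear modules over Sklyanin algebras}, J. London Math. Soc. 53 (1996).

\bibitem{TV} J. Tate and M. Van den Bergh, \emph{Homological properties of Sklyanin algebras}, Invent. Math. 124 (1996).

\bibitem{VdB} M. Van den Bergh, \emph{A translation principle for the four-dimensional Sklyanin algebras}, J. Algebra 184 (1996).

\bibitem{Wh} J. M. Whittaker, \emph{Interpolatory function theory}, Cambridge University Press, 1935.

\end{thebibliography}

\end{document}
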